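\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\SF}{\mathcal S}
\newcommand{\vre}{\varepsilon}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\trem}{\operatorname{trem}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title{Horocycle orbit closures in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closure of every horocycle orbit in the strata $\HH(2)$ and $\HH(1,1)$. A surface without horizontal saddle connections has a dense orbit unless it is an eigenform or an essential tremor of an eigenform. The orbit closure of every essential tremor of an eigenform has Hausdorff dimension exactly $11/2$. All other orbit closures have integer dimension.
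\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $G=\mathrm{SL}_2(\R)$ acts on every stratum of translation surfaces. Put
\[
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
U=\{u_s\},\qquad B=\{g_tu_s\}.
\]
The study of these actions has been guided by homogeneous dynamics, where Ratner \cite{Rat} showed that the closure of a unipotent orbit is a homogeneous submanifold. There is a counterpart for $G$-orbits in genus two, due to McMullen \cite{McM}, and for $G$-orbits and $B$-orbits in all strata, due to Eskin, Mirzakhani and Mohammadi \cite{EMi,EMM}.

For the horocycle flow $U$ the analogy fails. Chaika, Smillie and Weiss \cite[Theorems 1.8 and 1.9]{CSW} found $q\in\HH(1,1)$ with
\begin{equation}\label{eq:csw}
5.5\le \dim\overline{Uq}<6,
\end{equation}
where $\dim$ denotes Hausdorff dimension. Their surface is obtained from a double cover of a torus by a \emph{tremor}, a horizontal shear governed by a transverse measure, and is selected by a Baire category argument. In this paper we compute the dimension in \eqref{eq:csw} and find all the other orbit closures in genus two.

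\subsection{Main results}
Eigenforms and tremors are reviewed in \S\ref{sec:basics}. A tremor is \emph{essential} if the surface has no horizontal saddle connection and the transverse measure is not a multiple of $dy$.

\begin{thm}\label{thm:main}
Let $q$ be a translation surface of genus two. If $q$ is an essential tremor of an eigenform, then $\dim\overline{Uq}=11/2$. Otherwise $\dim \overline{Uq}$ is an integer. The dimensions which occur are
\[
1,2,3,4,5,7\ \text{ in }\HH(2),\qquad 1,2,3,4,5,\tfrac{11}{2},6,7,9\ \text{ in }\HH(1,1).
\]
\end{thm}

In particular the lower bound in \eqref{eq:csw} is an equality. Theorem \ref{thm:main} follows from a classification, whose main part is the following.

\begin{thm}\label{thm:class}
Let $q$ be a surface of genus two with no horizontal saddle connection. Then exactly one of the following holds.
\begin{enumerate}
\item $Uq$ is dense in the stratum of $q$.
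\item $q$ is an eigenform.
\item $q\in\HH(1,1)$ is an essential tremor of an eigenform.
\end{enumerate}
\end{thm}

Case (2) is already understood. In $\HH(2)$ the closure is the closed orbit $Gq$. In $\HH(1,1)$, by a theorem of Bainbridge, Smillie and Weiss \cite[Theorem 10.1]{BSW}, the orbit is dense in its eigenform locus unless $q$ is a real Rel deformation of a lattice surface.

\subsection{More detailed results}
Write $\Lambda_1\#_w\Lambda_2$ for the surface obtained by gluing the tori $\R^2/\Lambda_i$ along a slit with holonomy $w$. The pairs $(\Lambda_1,\Lambda_2)$ which give eigenforms of a fixed discriminant make up finitely many closed $G$-orbits, which we call \emph{types}. For a type $P$ and $c\neq0$, let
\[
\SF(P,c)=\overline{\bigl\{(u_c\Lambda_1)\#_{(H,0)}\Lambda_2:\ (\Lambda_1,\Lambda_2)\in P,\ H\neq0\bigr\}}\subset\HH(1,1).
\]

\begin{thm}\label{thm:fish}
If $q$ is an essential tremor of an eigenform, then $\overline{Uq}=\SF(P,c)$ for some $P$ and some $c\ne0$. Each set $\SF(P,c)$ has dimension $11/2$.
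\end{thm}

Surfaces with horizontal saddle connections reduce to simpler ones by \emph{surgeries}, which cut and reglue along horizontal segments and may insert a cylinder (see \S\ref{sec:hsc}). Let $\MM_L\subset\HH(2)$ be the set of surfaces having a horizontal saddle connection of length $L$ which is invariant under the hyperelliptic involution.

\begin{thm}\label{thm:hsc}
Suppose $q$ has a horizontal saddle connection. If $q$ is horizontally periodic, then $\overline{Uq}$ is a torus. Otherwise $q$ is obtained by a surgery from a surface $q'$ of one of the following kinds.
\begin{center}
\begin{tabular}{lll}
$q'$ & $\overline{Uq'}$ & $\dim\overline{Uq'}$\\ \hline
a torus & all tori & $3$\\
a torus with two marked points & homogeneous & $3,5$\\
a pair of tori & homogeneous & $3,4,6$\\
in $\HH(2)$, one horizontal saddle connection & $\overline{\MM_L}$ & $5$\\
in $\HH(2)$, no horizontal saddle connection & $Gq'$ or $\HH(2)$ & $3,7$
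\end{tabular}
\end{center}
At most one cylinder is inserted, and only in the first and fourth cases. The set $\overline{Uq}$ is the closure of the image of $\overline{Uq'}$ under the surgery, the inserted cylinder being given all twists. Its dimension is $\dim\overline{Uq'}$, plus one if a cylinder is inserted.
\end{thm}

\subsection{Earlier work and outline}
Minimal sets for $U$ were found by Smillie and Weiss \cite{SW}. For the dynamics inside eigenform loci and other rank one loci see \cite{CaW,BSW,CWY}. Chaika and Lindsey \cite{CL} showed that the $U$-orbit closure of almost every rotation of a surface is its $G$-orbit closure, and Arana-Herrera \cite{Ara} bounded the dimension of proper orbit closures away from that of the ambient locus. For the real Rel flow, Ospina \cite{Osp} described the orbit closure of every essential tremor of a double cover of a torus. We make no claims here about invariant measures or about higher genus.

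To prove Theorem \ref{thm:class} we study the set of limit points of $g_{-t}\overline{Uq}$ as $t\to\infty$. It is $B$-invariant, so \cite{EMM} applies to it. In \S\ref{sec:dense} we show that if it is the whole stratum, then $Uq$ is dense. As in \cite{McM}, this uses homogeneous dynamics on the tori of a splitting. In the remaining case $g_{-t}u_sq$ is close to an eigenform whenever $t$ is large and the surface lies in a given compact set. In \S\ref{sec:isol} we show that all these eigenforms have the same real multiplication, by an argument modeled on the linearization method of Dani and Margulis \cite{DM}, and deduce that $q$ is a tremor. Theorem \ref{thm:fish} is proved in \S\ref{sec:closure} and \S\ref{sec:dim}, and Theorems \ref{thm:hsc} and \ref{thm:main} in \S\ref{sec:hsc}.

\section{Basics}\label{sec:basics}

\subsection{Notation}
Throughout, $\HH$ is $\HH(2)$ or $\HH(1,1)$, with area one and labelled zeros. These strata have dimensions $7$ and $9$. The underlying surface is $M$, its set of zeros is $\Sigma$, and $\hol(\gamma)=(x(\gamma),y(\gamma))$. We write $v\times w$ for the determinant. Cylinders are maximal, and a cylinder is \emph{simple} if each boundary component is one saddle connection. \emph{Periodic} means horizontally periodic. A \emph{closed chain} is a closed concatenation of saddle connections.

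A Rel deformation moves one zero relative to the other and fixes the absolute periods. It is \emph{real} if the motion is horizontal. Real Rel commutes with $U$ and preserves horizontal cylinders. It can be used to collapse a horizontal saddle connection between the two zeros, giving a surface in $\HH(2)$, provided that any other one with the same initial and terminal zeros is longer \cite[\S6]{BSW}.

\subsection{Eigenforms}
The \emph{plane} of a surface is the span of $[dx]$ and $[dy]$ in $H^1(M;\R)$. The surface is an \emph{eigenform} if its plane is an eigenspace of an endomorphism of $H^1(M;\Z)$ which is self-adjoint for the intersection form. These endomorphisms generate a quadratic order, and $\EE_D\subset\HH$ is the set of eigenforms for which it has discriminant $D$. It is closed and $G$-invariant, and it is locally defined by fixing the plane. Its dimension is $3$ in $\HH(2)$ and $5$ in $\HH(1,1)$.

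\begin{thm}[\cite{EMM,McM,Cal,Vee}]\label{thm:emm}
Every closed $B$-invariant proper subset of $\HH$ lies in a finite union of the sets $\EE_D$. An eigenform with a horizontal cylinder is periodic. An eigenform in $\HH(2)$ is a lattice surface, so it is periodic if it has a horizontal saddle connection, and is horizontally uniquely ergodic otherwise.
\end{thm}

\subsection{The horocycle flow}

\begin{thm}[{\cite[Theorem 6.3]{MW}}]\label{thm:mw}
For each $\rho>0$ there is a compact set $K_\rho\subset\HH$ with the following property. Let $J$ be a compact interval, and suppose each saddle connection has length at least $\rho$ on $u_sq$ for some $s\in J$. Then $\{s\in J:u_sq\in K_\rho\}$ has measure at least $|J|/2$.
\end{thm}

By \cite{SW}, every $U$-orbit closure contains a periodic surface. The orbit closure of a periodic surface is a torus of cylinder twists, whose dimension is the rank over $\Q$ of the moduli of the cylinders.

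Besides Ratner's theorem, and Hedlund's theorem that nonperiodic horocycles are dense in finite-volume quotients of $G$, we use two results from homogeneous dynamics. The first is \cite[Theorem 2]{DM} and the second is a qualitative form of \cite[Theorem 1]{Str}.

\begin{thm}\label{thm:hom}
\emph{(a)} For a unipotent flow on a finite-volume homogeneous space, suppose $z_n\to z$, the point $z$ is generic for Haar measure, and $S_n\to\infty$. Then the orbit segments of length $S_n$ starting at $z_n$ equidistribute.

\emph{(b)} Let $z_n$ be points of a connected finite cover of the space of planar lattices of a given covolume, lying over lattices $\Lambda_n$. Let $J_n$ be intervals with $|J_n|\to\infty$ and $\min_{0\neq v\in\Lambda_n}\max_{s\in J_n}|u_sv|\to\infty$. Then the segments $\{u_sz_n:s\in J_n\}$ equidistribute.
\end{thm}

\begin{lem}\label{lem:circle}
Let $Y=\overline{Uq}$, in any stratum, and let $m>0$. Suppose that the periodic surfaces for which $m$ is not a rational combination of the moduli are dense in $Y$. Then for every $\theta$ the set $\{(u_sq,\theta+ms):s\in\R\}$ is dense in $Y\times\R/\Z$.
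\end{lem}

\begin{proof}
Its closure projects onto $Y$. By Kronecker's theorem the closure contains the whole fiber over each of these periodic surfaces.
\end{proof}

\subsection{Tremors}
We recall the following from \cite[\S\S2, 4, 6]{CSW}. A non-atomic signed transverse measure for the horizontal foliation of $q$ defines a \emph{foliation cocycle} $\beta\in H^1(M,\Sigma;\R)$. The tremor $\trem_\beta(q)$ is obtained by adding $\beta$ to the horizontal periods. It is always defined and has the same horizontal measured foliation as $q$. Tremors are continuous in $(q,\beta)$, are additive in $\beta$, and commute with $u_s=\trem_{s\,dy}$.

We write $\bar\beta$ for the image of $\beta$ in $H^1(M;\R)$. If there is no horizontal cylinder, a nonzero signed transverse measure has $\bar\beta\ne0$, by a theorem of Katok \cite[Proposition 2.4]{CSW}.

A bounded horizontally invariant function $f$ gives a cocycle $[f\,dy]$. The pairs $(q,[f\,dy])$ with $|f|\le c$ form a closed set, which is proper over $\HH$. The corresponding tremors move $q$ by at most $c$ in the sup-norm metric. This metric is proper, and $g_t$ is $e^{2|t|}$-Lipschitz for it.

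\section{Pairs of tori glued along slits}\label{sec:split}

Let $\Lambda_1,\Lambda_2$ be lattices with covolumes $A_1+A_2=1$, and let $T_i=\R^2/\Lambda_i$. If the segment $[0,w]$ embeds in both tori, then $\Lambda_1\#_w\Lambda_2\in\HH(1,1)$. If it embeds in $T_1$ and $w$ is primitive in $\Lambda_2$, then $\Lambda_1\#_w\Lambda_2\in\HH(2)$, and $T_2$ becomes a simple cylinder. Such a presentation is a \emph{splitting}. The construction is continuous and $G$-equivariant, splittings persist under small deformations, and every surface has infinitely many of them \cite[Theorem 1.7]{McM}.

By \cite[Theorem 8.3]{McM}, $\Lambda_1\#_w\Lambda_2$ lies in $\EE_D$ exactly when $(\Lambda_1,\Lambda_2)$ belongs to one of finitely many closed $G$-orbits, the types. In each such pair a real multiple of $\Lambda_1$ has finite index in $\Lambda_2$. So if $v\in\Lambda_1$ is primitive, there is a primitive vector $\rho v\in\Lambda_2$ with $\rho>0$. For fixed $D$ the numbers $\rho,A_1,A_2$ take finitely many values.

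Suppose now that we are in $\HH(1,1)$ and $0<|v\times w|<\min(A_1,A_2/\rho)$. In the direction of $v$ there are three cylinders. Two of them, $C_1\subset T_1$ and $C_2\subset T_2$, miss the slit. The third, $C_3$, has core $(1+\rho)v$, and the slit divides it into parallelograms of areas $|v\times w|$ and $\rho|v\times w|$. Write $\Lambda_1=\langle v,z\rangle$, with $z$ and $w$ on the same side of $v$. As in \cite{CM}, twisting the slit $k$ times in $C_3$ gives a new splitting of the same surface, with
\begin{equation}\label{eq:twist}
w^{(k)}=w+k(1+\rho)v,\qquad \Lambda_1^{(k)}=\langle v,\ z+k\rho v\rangle .
\end{equation}
The new tori have the same areas as the old ones, and differ from them only inside $C_3$.

\begin{lem}\label{lem:type}
There is $k_0=k_0(D)$ such that the twist \eqref{eq:twist} preserves the type whenever $k_0\mid k$.
\end{lem}

\begin{proof}
We may assume $v=(1,0)$. One twist applies $\tau=(u_{\rho/A_1},u_{\rho/A_2})^{\pm1}$ to the pair of lattices, and $\tau$ commutes with $U$. Consider the closed $U$-orbits of pairs of discriminant $D$ for which $v$ is primitive in $\Lambda_1$. Their number $N$ is finite, since each type has finitely many cusps. All $\tau$-iterates of the given orbit are among them, so $k_0=N!$ works.
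\end{proof}

A closed horizontal saddle connection in $\HH(1,1)$ has angle $\pi$ on one side. By hyperelliptic symmetry it bounds a simple cylinder. If there are four of them, the surface consists of simple cylinders $C_1,C_2$ of circumferences $\ell_1,\ell_2$ and a cylinder $C_3$ of circumference $\ell_1+\ell_2$. Each boundary component of $C_3$ is glued to both $C_1$ and $C_2$. If the heights are $b_i$, then there is a splitting whose slit crosses $C_3$, with
\begin{equation}\label{eq:areas}
A_i=\ell_i(b_i+b_3)\quad(i=1,2),\qquad \rho=\ell_2/\ell_1 .
\end{equation}

\begin{lem}\label{lem:three}
Let $p\in\HH(1,1)$ be periodic, and let $\Gamma$ be its graph of horizontal saddle connections. Moving the second zero vertically by a small $\kappa\ne0$ gives a surface with three cylinders as above. Those which are new have height $|\kappa|$, and their cores are rightward cycles in $\Gamma$. Letting $\kappa\to0$, we see that $p$ has the same form, with some heights possibly zero.
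\end{lem}

\begin{proof}
We may assume that an edge of $\Gamma$ joins the two zeros. After the deformation $dy$ is still exact near $\Gamma$, and the zeros lie on levels which differ by $\kappa$. So all horizontal separatrices are closed saddle connections. The new cylinders are filled by the intermediate level curves.
\end{proof}

\begin{lem}\label{lem:eig}
Let $p$ be an eigenform.
\begin{itemize}
\item[(i)] If a closed chain of horizontal saddle connections has nonzero holonomy, then $p$ is periodic.
\item[(ii)] The cores of the non-horizontal cylinders of $p$ span $H_1(M;\R)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By Theorem \ref{thm:emm} we may assume that $p\in\HH(1,1)$ and that no horizontal saddle connection is closed. If one can be collapsed by real Rel, we get an eigenform in $\HH(2)$ with a horizontal saddle connection. It is periodic, and so is $p$. Otherwise each zero emits to the right either no saddle connection or two of equal length. The hypothesis then forces all four to be present, so $p$ is periodic.

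(ii) Take a splitting with $w$ not horizontal. If the slit embeds in $T_i$, there are infinitely many primitive $v\in\Lambda_i$ with $|v\times w|<A_i$, and each is the core of a cylinder. This settles $\HH(1,1)$. In $\HH(2)$, add the core of the simple cylinder $T_2$, and the core of a non-horizontal cylinder crossing it. The latter exists because $p$ is a lattice surface.
\end{proof}

\section{A criterion for density}\label{sec:dense}

For a closed $U$-invariant set $F\subset\HH$, let $F_\infty$ be the set of limits of sequences $g_{-t_n}q_n$ with $q_n\in F$ and $t_n\to\infty$. It is closed and $B$-invariant.

\begin{prop}\label{prop:dense}
If $F_\infty=\HH$, then $F=\HH$.
\end{prop}

\begin{proof}
We begin with $\HH(1,1)$. Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Choose $p=\Lambda_1\#_{(0,1)}\Lambda_2$ so that $(J\Lambda_1,J\Lambda_2)$ is generic for $s\mapsto u_{-s}$ in the space $X$ of all pairs of lattices with covolumes $A_1,A_2$. Let $p_n=g_{-t_n}q_n\to p$, with $q_n\in F$ and $t_n\to\infty$. After applying small elements of $B$, we may assume that $p_n=\Lambda^n_1\#_{(0,1)}\Lambda^n_2$ with $\Lambda_i^n\to\Lambda_i$. For $H>0$ we have
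\[
g_tu_{He^{-t}}=\begin{pmatrix}e^t&H\\0&e^{-t}\end{pmatrix}
=\begin{pmatrix}1&0\\e^{-t}/H&1\end{pmatrix}g_{\log H}\,u_{-e^t/H}\,J .
\]
With $t=t_n$, this matrix maps $p_n$ into $F$ and maps the slit to $(H,e^{-t_n})$.

Let $H$ range over any fixed interval $[H_1,H_2]\subset(0,\infty)$. By Theorem \ref{thm:hom}(a), applied with the lengths $e^{t_n}/H_1$ and $e^{t_n}/H_2$, the pairs $u_{-e^{t_n}/H}J(\Lambda_1^n,\Lambda_2^n)$ become dense in $X$. Shrinking the interval, we conclude that $F$ contains every surface which has a splitting with areas $A_1,A_2$ and slit $(H,0)$, $H>0$. These surfaces form a $B$-invariant set of dimension $7$. By Theorem \ref{thm:emm} it is dense.

In $\HH(2)$ apply the same argument to $\Lambda_1$ alone. The image of the cylinder $T_2$ has core tending to $(H,0)$, so it converges along a subsequence. Thus for each $H>0$, the set $F$ contains a surface with slit $(H,0)$, areas $A_1,A_2$, and nonperiodic first torus. By Hedlund's theorem and Lemma \ref{lem:circle}, it contains all surfaces with this slit and these areas. As $H$ varies they form a $B$-invariant set of dimension $5$, which is again dense.
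\end{proof}

\section{Proof of Theorem \ref{thm:class}}\label{sec:isol}

In this section $q$ has no horizontal saddle connection and $F=\overline{Uq}\ne\HH$. By Proposition \ref{prop:dense} and Theorem \ref{thm:emm}, $F_\infty\subset\mathcal L=\bigcup_{D\le D_0}\EE_D$ for some $D_0$. We will show that $q$ is a tremor of an eigenform.

\subsection{The nearby real multiplication}
All the surfaces $hq$, $h\in G$, have the same underlying surface $M$. Let $e_1,e_2$ be the standard basis of $\R^2$, and put $\hgt(h)=|he_1|^{-2}$. If $h=kg_{-t}u_s$ with $k\in \mathrm{SO}(2)$, this \emph{height} equals $e^{2t}$.

For $\xi\in H^1(M;\R)$, let $\|\xi\|_p$ be the infimum of the lengths $\sum|a_j|\ell_p(c_j)$ of real cycles $\sum a_jc_j$ Poincar\'e dual to $\xi$. For an $\R^2$-valued class $\nu$, add the norms of the two coordinates. If $\alpha_1,\dots,\alpha_4$ is a symplectic basis of $H_1(M;\R)$ represented by real cycles of length at most $R$, then
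\begin{equation}\label{eq:n1}
\|\nu\|_p\le 8R\max_j|\nu(\alpha_j)|.
\end{equation}
Conversely, for $p$ in a compact set $K$ and any real cycle $\alpha$,
\begin{equation}\label{eq:n2}
|\nu(\alpha)|\le C_K\|\nu\|_p\,\ell_p(\alpha).
\end{equation}

Let $\VV$ be the set of planes in $H^1(M;\R)$ which are eigenspaces of a self-adjoint integral endomorphism generating a quadratic order of discriminant at most $D_0$. For $V\in\VV$, let $\omega_V\in V^\perp\otimes\R^2$ be the component of the class $([dx],[dy])$ of $q$ in the symplectic complement of $V$. Put
\[
d(h,V)=\|h\omega_V\|_{hq}.
\]

\begin{lem}\label{lem:gap}
For each compact $K\subset\HH$ there is $\vre_K>0$ with the following property. If $hq\in K$ and $\hgt(h)$ is large enough, there is exactly one $V(h)\in\VV$ with $d(h,V(h))\le\vre_K$. Moreover $d(h,V(h))\to0$ uniformly as $\hgt(h)\to\infty$. If $h'$ lies in a given bounded set and $\hgt(h)$ is large, then $V(h'h)=V(h)$.
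\end{lem}

\begin{proof}
Cover $K$ by finitely many period charts. A compact set of symplectic planes contains only finitely many members of $\VV$. Indeed, the plane and the two eigenvalues determine the integral endomorphism continuously, and the eigenvalues can be normalized to lie in a finite set. If $d(h,V)$ is small, then $V$ is close to the plane of $hq$. This gives uniqueness.

As the height tends to infinity, $hq$ approaches $\mathrm{SO}(2)F_\infty\subset\mathcal L$. This gives existence and convergence. The last assertion follows from $d(h'h,V)\le 2\|h'\|^2d(h,V)$.
\end{proof}

\subsection{Passing through a cusp}
The next lemma controls $d$ at times when the surface is far out in the stratum.

\begin{lem}\label{lem:cusp}
Let $h_n\in G$, let $I_n$ be compact intervals with an endpoint at $0$, and let $R>1$. Assume that $p_n=h_nq$ converges and that $\min_{s\in I_n}\hgt(u_sh_n)\to\infty$. Assume that for each $n$ there is a closed chain which, on $u_sp_n$ for all $s\in I_n$, has length at most $R$ and holonomy of norm at least $1/R$. Put $d_n(s)=d(u_sh_n,V(h_n))$. Then there are a compact set $K$ and a constant $C$ such that, along a subsequence,
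\[
\max_{s\in I_n}d_n(s)\le C\max\{d_n(s):s\in I_n,\ u_sp_n\in K\}\longrightarrow0 .
\]
\end{lem}

\begin{proof}
This is clear if $S_n=|I_n|$ is bounded, so let $S_n\to\infty$. We pass to subsequences freely. The limit $p$ of $p_n$ lies in $\mathcal L$. Identify the homology of $p_n$ with that of $p$, so that $V(h_n)$ becomes the plane $V$ of $p$. Write $\hol_s=(x_s,y)$ for the holonomy on $u_sp_n$, and $\nu_s$ for the $V^\perp$-component of its absolute part.

Each saddle connection in the given chain has vertical component $O(1/S_n)$. So we may assume that the chain represents a fixed class $\gamma$, and converges to a horizontal closed chain of $p$ with nonzero holonomy. By Lemma \ref{lem:eig}(i), $p$ is periodic. Let $\Gamma$ be its graph of horizontal saddle connections, and let $W$ be the image of $H_1(\Gamma;\R)$ in $H_1(M;\R)$. For $\gamma'\in W$, let $\lambda$ be the ratio of the holonomies of $\gamma'$ and $\gamma$ on $p$. Then $V$ annihilates $\gamma'-\lambda\gamma$, and therefore
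\begin{equation}\label{eq:prop}
\hol_s(\gamma')=\lambda\hol_s(\gamma)+\nu_s(\gamma'-\lambda\gamma).
\end{equation}
If some edge of $\Gamma$ joins the first zero to the second, fix one and let $\kappa_n$ be its vertical component on $p_n$. Otherwise let $\kappa_n=0$.

\step{Case 1: $\kappa_nS_n$ is bounded.}
The cylinders of $p$ persist on $p_n$. Let $\gamma_i$ be their cores, oriented to the right, and let $a_i$ be their areas on $p_n$. Fix a norm on $W$ and a small $\vre>0$. Let $I_n'\subset I_n$ be the largest interval containing $0$ on which $\nu_s|_W$ has norm at most $\vre$. By \eqref{eq:prop}, for $s\in I_n'$ we have $x_s(\gamma_i)\asymp1$, and all edges of $\Gamma$ have bounded length. For $\alpha\in H_1(M,\Sigma;\R)$ put
\begin{equation}\label{eq:alpha}
\alpha(s)=\alpha-\sum_ik_i(s)\,(\gamma_i\cdot\alpha)\,\gamma_i,\qquad k_i(s)=\frac{a_i\,s}{x_0(\gamma_i)\,x_s(\gamma_i)} .
\end{equation}

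We claim that for fixed $\alpha$ and all $s\in I_n'$, the class $\alpha(s)$ has a real representative of bounded length on $u_sp_n$. If $\alpha$ is an edge of $\Gamma$, then $\alpha(s)=\alpha$. Now let $\sigma_i$ be a bounded saddle connection crossing the $i$-th cylinder of $p_n$ upward. We may assume that its class does not depend on $n$. Its holonomy is $(0,a_i/x_0(\gamma_i))$ plus a bounded multiple of $\hol_0(\gamma_i)$, and
\[
u_s\bigl(0,a_i/x_0(\gamma_i)\bigr)-k_i(s)\hol_s(\gamma_i)=\bigl(0,a_i/x_s(\gamma_i)\bigr).
\]
So $\sigma_i-\lfloor k_i(s)\rfloor\gamma_i$ is a bounded saddle connection on $u_sp_n$. The edges and the $\sigma_i$ span $H_1(M,\Sigma;\R)$, which proves the claim.

On absolute homology the map $\alpha\mapsto\alpha(s)$ is symplectic. Fix a symplectic basis $(\alpha_j)$ and put $\Phi_n(s)=\bigl(\nu_s(\alpha_j(s))\bigr)_j$. By Theorem \ref{thm:mw} there is a compact $K$ such that $u_sp_n\in K$ on at least half of every interval containing $0$. By \eqref{eq:n1} and \eqref{eq:n2}, on $I_n'$ we have
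\begin{equation}\label{eq:compare}
d_n(s)\le C|\Phi_n(s)|,\qquad\text{and}\qquad |\Phi_n(s)|\le Cd_n(s)\ \text{ if }u_sp_n\in K.
\end{equation}
The function $\Phi_n(s)\prod_ix_s(\gamma_i)$ is a polynomial of degree at most four. So the Remez inequality gives, for every interval $J$ with $0\in J\subset I_n'$,
\begin{equation}\label{eq:remez}
\max_J|\Phi_n|\le C\max\{|\Phi_n(s)|:s\in J,\ u_sp_n\in K\}.
\end{equation}

Suppose that $\max_{I_n'}|\Phi_n|\ge\delta$ for a small fixed $\delta$ and infinitely many $n$. Since $\Phi_n(0)\to0$, we can choose $J$ with $\max_J|\Phi_n|=\delta$. By \eqref{eq:compare} and \eqref{eq:remez} there is $s\in J$ with $u_sp_n\in K$ and $\delta/C^2\le d_n(s)\le C\delta\le\vre_K$. For large $n$ this contradicts Lemma \ref{lem:gap}. So $\max_{I_n'}|\Phi_n|\to0$. Since $\alpha(s)=\alpha$ for $\alpha\in W$, we also get $\nu_s|_W\to0$ uniformly on $I_n'$. Hence $I_n'=I_n$ for large $n$, and
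\begin{equation}\label{eq:Phi}
\max_{I_n}|\Phi_n|\to0 .
\end{equation}
The lemma now follows from \eqref{eq:compare} and \eqref{eq:remez}.

\step{Case 2: $|\kappa_n|S_n\to\infty$.}
Apply Case 1 to the subinterval of length $1/|\kappa_n|$ containing $0$. Since $\nu_s|_W\to0$ there, the vertical component of $\nu_0|_W$ is $o(\kappa_n)$. By \eqref{eq:prop}, $y(\gamma')=o(\kappa_n)$ for each $\gamma'\in W$.

Compare $p_n$ with the surface of Lemma \ref{lem:three} for $\kappa=\kappa_n$. On the edges of $\Gamma$ their holonomies differ by $(o(1),o(\kappa_n))$. So $p_n$ also has three cylinders, with the same cores $\gamma_i\in W$. The new ones have height $(1+o(1))|\kappa_n|$ and slope $o(\kappa_n)$. The chain $\gamma$ has vertical variation $o(\kappa_n)$, so it crosses none of the three. It therefore lies in the span $W'$ of their cores, which is Lagrangian.

Now repeat Case 1 on $I_n$, using the three cylinders, with $W'$ in place of $W$ and the cores in place of the edges of $\Gamma$. This is possible because the cores and the three $\sigma_i$ span the five-dimensional space $H_1(M,\Sigma;\R)$.
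\end{proof}

\subsection{The real multiplication is constant}

\begin{prop}\label{prop:const}
There is $V\in\VV$ such that for each compact $K$, we have $V(h)=V$ whenever $hq\in K$ and $\hgt(h)$ is large enough.
\end{prop}

\begin{proof}
Fix $K$ and $R$. In Steps 1 and 2 we assume that $hq,h'q\in K$ and that both heights are large in terms of $K$ and $R$.

\step{Step 1.} \emph{If a closed chain has length at most $R$ and holonomy of norm at least $1/R$ on both $hq$ and $h'q$, then $V(h)=V(h')$.}

Multiply $h$ and $h'$ on the left by bounded elements, so that the holonomy is $(1,0)$ on both surfaces. Then $h'=u_Sh$ for some $S$. The length of the chain on $u_shq$ and the quantity $|u_she_1|$ are convex in $s$. So a sequence of counterexamples would contradict Lemma \ref{lem:cusp}.

\step{Step 2.} \emph{If a saddle connection $w$ has length at most $R$ on both $hq$ and $h'q$, then $V(h)=V(h')$.}

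As before, we may assume that $w$ has holonomy $(2,0)$ on both surfaces and $h'=u_Sh$. Let $K'$ be a compact set containing these surfaces and the set $K_1$ of Theorem \ref{thm:mw}. Consider the times $s$ between $0$ and $S$ with $u_shq\in K'$. On this compact set of times $V(u_sh)$ is locally constant. It suffices to show that it takes the same value at the two ends of each gap.

By Theorem \ref{thm:mw}, some saddle connection $\delta$ has length at most $1$ throughout the gap. One of $w$, $\delta$, $w\pm\delta$ is a closed chain. At both ends of the gap it has length at most $3$, and its holonomy is bounded below in terms of $K'$. So Step 1 applies.

\step{Step 3.}
Enlarge $K$ so that it is rotation invariant and contains $g_\tau K_1$ for $|\tau|\le1$. For fixed large $t$, consider the times $s$ with $u_sg_{-t}q\in K$. Across each gap some saddle connection has length at most $1$. By Step 2, $V(u_sg_{-t})$ takes a single value $V_t$ at these times.

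Since $q$ has no horizontal saddle connection, Theorem \ref{thm:mw} shows that $Ug_{-t}q$ meets $K_1$. Hence $V_{t'}=V_t$ for $|t'-t|\le1$, and $V_t$ is eventually constant. Enlarging $K$ does not change this constant.
\end{proof}

\subsection{Identifying the tremor}
Let $V$ be as in Proposition \ref{prop:const}, and write $\omega_V=(\xi,\eta)$.

\step{Step 1: $\eta=0$.}
Choose $h_n$ with $h_nq\in K_1$ and $h_ne_1\to0$. For a closed curve $\alpha$, \eqref{eq:n2} gives
\[
|\xi(\alpha)h_ne_1+\eta(\alpha)h_ne_2|\le C\,d(h_n,V)\,\|h_n\|\,\ell_q(\alpha)=o(\|h_n\|).
\]
Since $|h_ne_2|/\|h_n\|\to1$, we get $\eta(\alpha)=0$.

\step{Step 2: a rate.}
\emph{For each compact $K$ there is $C$ such that $d(h,V)\le C/\hgt(h)$ for all $h\in B$ of large height with $hq\in K$.}

Otherwise there are $h_n\in B$, of heights $e^{2t_n}\to\infty$, such that $h_nq\to p\in\mathcal L$ and
\[
N_n=d(h_n,V)=e^{-t_n}\|\xi\|_{h_nq}\quad\text{satisfies}\quad N_n\to0,\quad e^{2t_n}N_n\to\infty .
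\]
Identify the homology of $h_nq$ with that of $p$. We may assume that $\xi_n=\xi/\|\xi\|_{h_nq}$ converges to some $\xi_\infty\ne0$. By Lemma \ref{lem:eig}(ii), $p$ has a non-horizontal cylinder whose core satisfies $\xi_\infty(\gamma)\neq0$.

Let $r_n$ be the rotation making this cylinder horizontal on $r_nh_nq$, and let $S_n=N_n^{-1/2}$. For $s\in[0,S_n]$ we have $|u_sr_nh_ne_1|\le(1+S_n)e^{-t_n}\to0$. So Lemma \ref{lem:cusp} applies to $r_nh_n$ and $[0,S_n]$. Since the cylinder is not horizontal on $p$, we have $|u_{S_n}r_nh_ne_1|\asymp S_ne^{-t_n}$. Thus \eqref{eq:Phi} says that $\xi_n(\alpha(S_n))/S_n\to0$ for every $\alpha\in H_1(M;\R)$.

By \eqref{eq:prop} and \eqref{eq:alpha}, $k_i(S_n)/S_n$ tends to the modulus $m_i$ of the corresponding cylinder of $p$, or to $m_i=0$ for a new cylinder. Hence $\sum_i m_i(\gamma_i\cdot\alpha)\xi_\infty(\gamma_i)=0$. Taking $\alpha$ dual to $\xi_\infty$ gives $\sum_i m_i\xi_\infty(\gamma_i)^2=0$. This contradicts the choice of $\gamma$.

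\step{Step 3: the same rate on the geodesic.}
\emph{There are $t_n\to\infty$ with $\|\xi\|_{g_{-t_n}q}\le Ce^{-t_n}$.}

The geodesic may diverge, so Step 2 does not apply directly. For $X>0$, let $\sigma_X$ minimize $|y|$ among the saddle connections of $q$ with $|x|\le X$. Every surface in $\HH$ has a saddle connection of bounded length, so $0<|y(\sigma_X)|\le C/X$. It follows that $|x(\sigma_X)|\to\infty$. Put
\[
\delta=\sigma_X,\qquad e^t=|x(\delta)|,\qquad w=\sigma_{e^t/2},\qquad b=e^t|y(w)|\le 2C .
\]
Then $|y(\delta)|\le|y(w)|$. There is a sequence $X\to\infty$ along which either $\delta$ is closed, or both $\delta$ and $w$ join distinct zeros. Accordingly let $\gamma$ be the closed chain $\delta$ or $\delta\pm w$.

Let $J=[-1/(8b),1/(8b)]$. For $s\in J$, on $u_sg_{-t}q$ the chain $\gamma$ has bounded length and horizontal holonomy of size at least $1-\frac12-\frac14$. Every saddle connection of $q$ has $|x|>e^t/2$ or $|y|\ge|y(w)|$. So it has length at least $1/8$ on $u_sg_{-t}q$ for some $s\in J$. By Theorem \ref{thm:mw} there is $s_0\in J$ with $u_{s_0}g_{-t}q\in K_{1/8}$.

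Apply Lemma \ref{lem:cusp} to $u_{s_0}g_{-t}$ and the interval from $0$ to $-s_0$. With Step 2 it gives $e^{-t}\|\xi\|_{g_{-t}q}=d(g_{-t},V)\le Ce^{-2t}$ along a subsequence.

\step{Step 4: conclusion.}
By Step 3 there are real cycles $c_n$ dual to $\xi$ such that, on $q$,
\[
\int_{c_n}|dx|=O(1),\qquad\int_{c_n}|dy|\to0 .
\]
Let $\mu$ be a weak limit of the signed measures $\phi\mapsto\int_{c_n}\phi\,dx$, restricted to $M\smallsetminus\Sigma$. For a smooth form $\phi\,dx+\psi\,dy$ supported away from $\Sigma$, the integrals over $c_n$ tend to $\int\phi\,d\mu$.

Applied to exact forms, this shows that $\mu$ is horizontally invariant. So it comes from a signed transverse measure, which has no atoms because all leaves are infinite. Applied to closed forms, it shows that the absolute class of this transverse measure is $\pm\xi$. Thus $\xi=\bar\beta$ for a foliation cocycle $\beta$.

The surface $q_0=\trem_{-\beta}(q)$ has plane $V$. So it is an eigenform without horizontal saddle connections, and $q=\trem_\beta(q_0)$. If $\xi=0$, then $q$ is an eigenform. If $\xi\neq0$, then the tremor is essential, because $[dy]\in V$. In that case $q_0$ is not uniquely ergodic, so $q\in\HH(1,1)$ by Theorem \ref{thm:emm}. This proves that one of the three cases of Theorem \ref{thm:class} holds. They are mutually exclusive by Theorem \ref{thm:fish}, whose proof does not use this section. \qed

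\section{Orbit closures of tremors}\label{sec:closure}

Fix a type $P$. Let $Z_P$ be the closure of the set of pairs
\begin{equation}\label{eq:gen}
\bigl(\Lambda_1\#_{(H,0)}\Lambda_2,\ [(1_{T_1}-A_1)\,dy]\bigr),\qquad (\Lambda_1,\Lambda_2)\in P,\ H\ne0 .
\end{equation}
The tremor by $c$ times this cocycle applies $u_{cA_2}$ to $T_1$ and $u_{-cA_1}$ to $T_2$. The map $(p,\beta)\mapsto\trem_{c\beta}(p)$ is continuous and proper on $Z_P$. Hence
\begin{equation}\label{eq:SZ}
\SF(P,c)=\{\trem_{c\beta}(p):(p,\beta)\in Z_P\}.
\end{equation}

\begin{lem}\label{lem:approx}
Suppose $p$ has splittings of type $P$ whose directions tend to the horizontal, and $1_{T_1^n}\to f$ weakly. Then $f$ is horizontally invariant and $(p,[(f-A_1)\,dy])\in Z_P$.
\end{lem}

\begin{proof}
Rotate $p$ by a small angle so that the $n$-th slit is horizontal. This gives pairs of the form \eqref{eq:gen}. Their closed forms, viewed on $p$, are uniformly bounded and converge weakly to $(f-A_1)\,dy$. So the limit is closed, and the classes converge.
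\end{proof}

For $D=4$ the next lemma is essentially \cite[Proposition 3.5]{CSW}. The proof follows Masur's proof of his criterion for unique ergodicity \cite{Mas,MT}.

\begin{lem}\label{lem:slit}
Let $p\in\EE_D\subset\HH(1,1)$ have no horizontal saddle connection, and suppose it is not horizontally uniquely ergodic. Then it has exactly two ergodic probability measures, which are the normalized restrictions of area to a set $X$ and to its complement. Moreover there are $t_n\to\infty$ and splittings $p=\Lambda^n_1\#_{w_n}\Lambda^n_2$ of a fixed type, such that $g_{-t_n}w_n\to0$, the lattices $g_{-t_n}\Lambda_i^n$ converge, and $1_{T_1^n}\to1_X$ in $L^1$.
\end{lem}

\begin{proof}
Every surface in $\HH$ has a cylinder of circumference at most a constant $C$ \cite{Vor}. Take one on $g_{-t}p$, and increase $t$ until the vertical component of its core equals $C$. This gives $t_n\to\infty$ such that $M_n=g_{-t_n}p$ has a periodic direction bounded away from the horizontal. Describe that direction as in Lemma \ref{lem:three}. By \eqref{eq:areas} and the finiteness of the set of types,
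\begin{equation}\label{eq:bdd}
\ell_1,\quad\ell_2,\quad b_1+b_3,\quad b_2+b_3\quad\text{are all }\asymp1 .
\end{equation}
Pass to a subsequence so that the direction, circumferences, heights and twists converge. The cylinders of positive limiting height glue together to form a translation surface $M_\infty$ of area one. It is connected unless both the height and the twist of $C_3$ tend to zero. In that case it consists of two tori, and $M_n$ has a splitting whose slit tends to zero and whose tori converge to these.

A rectangle $Q\subset M_\infty$, with horizontal and vertical sides and away from the singular points, corresponds to rectangles $Q_n\subset M_n$. Say that $Q$ has \emph{label} $\mu$ if the normalized length measures on horizontal segments of $Q_n$, of length bounded below, converge to $\mu$ as measures on $p$. On $p$ the vertical side of $Q_n$ has length $O(e^{-t_n})$. So it suffices to check this along one horizontal line of $Q_n$.

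There are finitely many ergodic measures. By the theorems of Birkhoff and Egorov, after passing to a subsequence, every rectangle in a countable cover has an ergodic measure as its label. Overlapping rectangles have the same label. So each component of $M_\infty$ has a label, and it is the limit of normalized area on the corresponding part of $M_n$.

Conversely, take a generic point of any ergodic measure $\mu$. On $M_n$ its horizontal trajectory alternately crosses $C_3$ and one of $C_1,C_2$. By \eqref{eq:bdd}, it crosses a cylinder of height bounded below within bounded time. So $\mu$ is the label of a component.

It follows that $M_\infty$ has two components, and that their labels $\mu_1\ne\mu_2$ are the only ergodic measures. The area measure is $A_1\mu_1+A_2\mu_2$, and $\mu_1\perp\mu_2$. So $A_1\mu_1$ is the restriction of area to a set $X$. Finally $1_{T_1^n}\to1_X$ weakly, and hence in $L^1$.
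\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:fish}]
Let $q$ be an essential tremor of an eigenform $p$. Apply Lemma \ref{lem:slit} to $p$, let $P$ be the resulting type, and let $\beta=[(1_X-A_1)\,dy]$. Every foliation cocycle is a combination of $\beta$ and $dy$. So after moving $q$ along its orbit we have $q=\trem_{c\beta}(p)$ with $c\ne0$. By \eqref{eq:SZ} it suffices to show that the orbit closure of $(p,\beta)$ is $Z_P$. Since $y(w_n)\to0$, Lemma \ref{lem:approx} gives $(p,\beta)\in Z_P$.

For the other inclusion, fix $H\neq0$ and $\vre>0$, and let $J_n=\{s:|x(u_sw_n)-H|\le\vre\}$. Then $|J_n|\to\infty$. Suppose that nonzero vectors $v_n\in\Lambda_1^n$ had $u_sv_n$ bounded for $s\in J_n$. Then $v_n=\kappa_nw_n+(\lambda_n,0)$ with $\kappa_n,\lambda_n$ bounded, and so $g_{-t_n}v_n\to0$. This is impossible because $g_{-t_n}\Lambda_1^n$ converges.

By Theorem \ref{thm:hom}(b), the pairs $u_s(\Lambda^n_1,\Lambda^n_2)$, $s\in J_n$, become dense in $P$. Also $U$ preserves area, and $1_X-1_{T_1^n}\to0$ in $L^1$. Letting $\vre\to0$, we see that every pair \eqref{eq:gen} is a limit of points $u_s(p,\beta)$.
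\end{proof}

\section{The Hausdorff dimension}\label{sec:dim}

We now prove that $\dim\SF(P,c)=11/2$. Let $D$ be the discriminant of $P$. If $(p,\beta)\in Z_P$, then $\beta=[f\,dy]$ with $|f|\le1$ and $\int f=0$. Hence $\bar\beta\in V^\perp$, where $V$ is the plane of $p$.

\subsection{Proof of the lower bound}
For $D=4$ this was deduced in \cite{CSW} from \cite{CHM}. For nonsquare $D$, the dimension of the set of non-uniquely ergodic directions was computed by Wei and Yang \cite{WY}. We need a statement for each type, so we give a direct construction based on the area exchange method of Masur and Smillie (see \cite{MT,CM}). Step 1 is a variant of the checkerboard argument in \cite[\S10]{CSW}.

\step{Step 1.} \emph{If $(p,\beta)\in Z_P$ and $0\le r\le1$, then $(p,r\beta)\in Z_P$.}

The numbers $r\in[0,1]$ with this property form a closed multiplicative semigroup. So it suffices to find such $r<1$ arbitrarily close to $1$. Let $(p,\beta)$ be as in \eqref{eq:gen}, with $H=1$ and nonperiodic tori. The group $\pm B$ acts on $Z_P$ by transporting the function $f$, and by Hedlund's theorem the orbit of $(p,\beta)$ is dense. So we need only consider this pair.

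Let $\vre>0$ be small. The values of $y$ on primitive vectors of $\Lambda_1$ are dense. Choose primitive $v_n\in\Lambda_1$ with $|v_n|\to\infty$, $y(v_n)\to\vre$, and constant $\rho$. Twist as in \eqref{eq:twist}, with $k_0\mid k$. As $k\to\infty$, the slit tends in direction to $v_n$, and the indicator function of the new first torus tends weakly to $1_{C_1}+\frac1{1+\rho}1_{C_3}$.

Choose $k=k_n$ large and pass to a subsequence. Lemma \ref{lem:approx} then applies, with a limit $f$ satisfying
\[
\int f=A_1,\qquad \int_{T_1}f=A_1-\frac{\vre\rho}{1+\rho}.
\]
By ergodicity $f$ is constant on each $T_i$. So $f-A_1=r(1_{T_1}-A_1)$, where $r=1-\vre\rho/((1+\rho)A_1A_2)$.

\step{Step 2: a Cantor set of foliations.}
Let $N_n=2^n$ and $\vre_n=n^{-2}$ for $n\ge n_0$, where $n_0$ is large. We construct splittings of type $P$ with slit $w_n$ and first lattice $\langle v_{n-1},v_n\rangle$, by the rule
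\begin{equation}\label{eq:rec}
w_{n+1}=w_n+j_nv_n,\qquad v_{n+1}=v_{n-1}+a_nv_n .
\end{equation}
The \emph{digit} $(a_n,j_n)$ is any pair with
\[
j_n=k(1+\rho_n)\in[\vre_nN_n,2\vre_nN_n],\qquad a_n\in(k\rho_n+\Z)\cap[N_n,2N_n],\qquad k\in k_0\Z,
\]
where $\rho_n$ is the ratio attached to $v_n$. This is the twist \eqref{eq:twist} followed by a change of basis. We let the initial pair of lattices, with its basis, vary in one $G$-orbit. Then $\rho_n$ depends only on the earlier digits. There are $\asymp\vre_nN_n^2$ choices for the $n$-th digit.

The quantities $\alpha_n=-y(v_n)/y(v_{n-1})$ and $\zeta_n=y(w_n)/y(v_{n-1})$ satisfy
\begin{equation}\label{eq:ifs}
(\alpha_n,\zeta_n)=\frac{(1,\ j_n-\zeta_{n+1})}{a_n+\alpha_{n+1}} .
\end{equation}
The right side contracts the square $[0,\frac14]^2$ into $[\frac1{3N_n},\frac1{N_n}]\times(0,2\vre_n]$. So each sequence of digits determines a unique point $(\alpha_{n_0},\zeta_{n_0})$ for which all $(\alpha_n,\zeta_n)$ lie in the square. Let $\mathcal C$ be the set of these points.

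Take a point of $\mathcal C$, and any initial horizontal components satisfying
\[
0<x(v_{n-1})<x(v_n),\qquad 0<x(w_n)<x(v_n)
\]
for $n=n_0$. The covolume $A_1$ then determines the vertical components. By \eqref{eq:rec} these inequalities hold for all $n$, and so
\[
0<\frac{v_n\times w_n}{v_n\times v_{n-1}}=\frac{\zeta_nx(v_n)+\alpha_nx(w_n)}{x(v_n)+\alpha_nx(v_{n-1})}\le3\vre_n .
\]
Thus the initial data define a surface $p\in\EE_D$, and all the twists are allowed. By Lemma \ref{lem:type} they preserve the type. The directions of $w_n$ tend to the horizontal, and the $n$-th twist changes $T_1$ by a set of area $O(\vre_n)$. So $1_{T_1^n}$ converges in $L^1$ to the indicator function of a set $X$ of area $A_1$. By Lemma \ref{lem:approx} and Step 1,
\begin{equation}\label{eq:spike}
(p,r\beta)\in Z_P\quad\text{for }0\le r\le1,\qquad\text{where }\beta=[(1_X-A_1)\,dy].
\end{equation}

\step{Step 3.} $\dim\mathcal C\ge3/2$.

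Let $\mathfrak m$ be the measure on $\mathcal C$ obtained by choosing each digit uniformly. Put $Q_n=\prod_{n_0\le i<n}N_i$. The quantities $C^n$, $N_n$ and $\prod_{i<n}\vre_i^{-1}$ are all $Q_n^{o(1)}$. So fixing the digits with index less than $n$ gives a \emph{cell} of mass $Q_n^{-2+o(1)}$.

For distinct $i$-th digits, the points $(a_i+\alpha_{i+1},\,j_i-\zeta_{i+1})$ are at distance at least $3/4$. The inverse of \eqref{eq:ifs} at step $i$ is $O(N_i^2)$-Lipschitz. So distinct cells are at distance at least $Q_n^{-2-o(1)}$. Therefore a disc of small radius $r$ meets at most one cell, for some $n$ with $Q_n=r^{-1/2+o(1)}$. This cell has mass $r^{1+o(1)}$.

The disc also lies in a horizontal strip of half-width $r$. Suppose that, given the digits before the $i$-th, this confines $(\alpha_i,\zeta_i)$ to a strip $|\zeta-m\alpha-e|\le\tau$ with $|m|\le1$ and $3N_i\tau\le\frac14$. If the strip meets the square, then $|e|\le1$. Dividing by $\alpha_i$ gives
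\[
|j_i-\zeta_{i+1}-m-e(a_i+\alpha_{i+1})|\le3N_i\tau .
\]
This is again a strip of slope at most one in absolute value, now for $(\alpha_{i+1},\zeta_{i+1})$. It also forces $|j_i-ea_i|\le2$. For each unit interval of values of $a_i$ this leaves $O(1)$ digits. So the proportion of admissible digits is $O(1/(\vre_iN_i))$.

The induction continues up to an index $n'$ with $Q_{n'}=r^{-1+o(1)}$. Hence the mass of the disc is at most
\[
r^{1+o(1)}\prod_{n\le i<n'}\frac{C}{\vre_iN_i}=r^{3/2+o(1)} .
\]
The mass distribution principle gives the claim.

\step{Step 4.}
Remove from $\mathcal C$ the countably many lines on which a saddle connection can be horizontal, and fix a remaining point. The corresponding surfaces $p$ have the same horizontal foliation up to scale. Their horizontal period vectors fill an open subset of the three-dimensional space of classes with absolute part in $V$.

By Lemma \ref{lem:slit} and Katok's theorem, the foliation cocycles with absolute part in $V^\perp$ form a line transverse to this space. The line depends only on the foliation, and the cocycle $\beta$ in \eqref{eq:spike} spans it. So the period vectors of the surfaces $\trem_{cr\beta}(p)$ form a set of dimension at least $4$.

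Tremors do not change vertical periods. Hence these sets lie in distinct fibers of the smooth map $(\alpha_{n_0},\zeta_{n_0})$. By the slicing inequality \cite[Proposition 11.1]{CSW}, $\dim\SF(P,c)\ge 3/2+4$. \qed

\subsection{Proof of the upper bound}
The main point is that the direction of $\bar\beta$ is a Lipschitz function of $p$. We first need a uniform version of Masur's bound \cite{Mas} on divergent directions. The covering argument is standard.

\begin{lem}\label{lem:div}
The set of $p\in\EE_D$ for which $g_{-t}p$ diverges as $t\to\infty$ has dimension at most $9/2$.
\end{lem}

\begin{proof}
Fix $\vre>0$. By \cite[Lemma 7.5]{EMa} and \cite[\S2.3]{Ath} there is $C$ with the following property. For every large $\tau$ there are a proper continuous function $\varphi\ge1$ on $\HH$ and a constant $b$, such that $\varphi(hp)\le C\varphi(p)$ for $\|h\|\le2$, and
\[
\int_{\mathrm{SO}(2)}\varphi(g_\tau kp)\,dk\le Ce^{-(1-\vre)\tau}\varphi(p)+b .
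\]
Let $u^-_s$ be the transpose of $u_s$, and take $m=e^{2\tau}$ to be a large integer. For $s\in[0,1]$, the matrix $g_{-\tau}u_s^-$ differs by a bounded left factor from some $g_\tau k$, with $k$ a bi-Lipschitz function of $s$. It follows that for $p$ outside a compact set $K$,
\[
\sum_{j=0}^{m-1}\varphi(g_{-\tau}u^-_{j/m}p)\le m^{1/2+\vre}\varphi(p).
\]
Let $K'=\bigcup_{0\le s\le 1}u^-_sK$. Iterating along the base $m$ expansion of $s$ gives
\[
\bigl|\{s\in[0,1]:\ g_{-i\tau}u_s^-p\notin K'\text{ for }0\le i<n\}\bigr|\le\varphi(p)\,m^{-n(1/2-\vre)} .
\]

Let $\Omega\subset\EE_D$ be a bounded set of points whose backward geodesics avoid the $1$-neighborhood of $K'$. The points within $m^{-n}$ of $\Omega$ avoid $K'$ up to time $n\tau$. By Fubini's theorem they form a set of volume $O(m^{-n(1/2-\vre)})$ in $\EE_D$. So $\dim\Omega\le9/2+\vre$. The divergent points are covered by countably many sets $g_t\Omega$.
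\end{proof}

It is convenient to allow all areas, which raises dimensions by one. Cover $\EE_D$ by countably many precompact boxes $O_x\times O_y$ in period coordinates, on each of which a fixed triangulation persists. Both factors are three-dimensional, and the horizontal measured foliation depends only on $y\in O_y$. Let $\mathcal N\subset O_y$ be the set where it is not ergodic. By Masur's criterion \cite{Mas} these surfaces have divergent backward geodesics. So Lemma \ref{lem:div} gives $\dim(O_x\times\mathcal N)\le11/2$, and hence $\dim\mathcal N\le5/2$.

Identify the surfaces in a box by the maps which are affine on triangles. Then $dy$ is a piecewise constant form which depends linearly on $y$. For two pairs $(p,\beta),(p',\beta')\in Z_P$ over the box, we get
\begin{equation}\label{eq:lip}
|\bar\beta\wedge\bar\beta'|=\Bigl|\int ff'\,dy\wedge dy'\Bigr|\le\int|dy\wedge(dy'-dy)|\le C|y-y'| .
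\end{equation}

Fix $k$, and consider the pairs with $|\bar\beta|\ge1/k$. They have $y\in\mathcal N$. The intersection form is an area form on the plane $V^\perp$. So by \eqref{eq:lip}, the line $\R\bar\beta$ is a Lipschitz function of $y$ on this set. The periods of $\trem_{c\beta}(p)$ are $(x+c\beta,y)$, and $x+c\beta$ lies in the four-dimensional space of classes with absolute part in $V+\R\bar\beta$. So these surfaces form a set of dimension at most $5/2+4$.

The pairs with $\bar\beta=0$ give eigenforms. Taking the union over $k$ and returning to area one, we obtain $\dim\SF(P,c)\le11/2$. This completes the proof of Theorem \ref{thm:fish}. \qed

\section{Surfaces with horizontal saddle connections}\label{sec:hsc}

\subsection{One saddle connection in $\HH(2)$}

\begin{prop}\label{prop:one}
If $q\in\HH(2)$ has exactly one horizontal saddle connection $\sigma$, of length $L$, then $\overline{Uq}=\overline{\MM_L}$.
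\end{prop}

\begin{proof}
The involution preserves $\sigma$, so $F=\overline{Uq}\subset\overline{\MM_L}$. For $0<A<1$, let $Y_A\subset\MM_L$ be the set of periodic surfaces consisting of a simple cylinder of area $A$ and circumference $H$, and a cylinder of circumference $H+L$. Here $H>0$ and the twists are arbitrary.

\step{Step 1.} \emph{Suppose surfaces $q_n\in F\cap\MM_L$ have cylinders $C_n$ whose areas tend to $A\in(0,1)$ and whose core holonomies satisfy $0\ne y(v_n)\to0$. Then $Y_A\subset F$.}

A cylinder with core $v$ which is crossed by $\sigma$ has area at most $L|y(v)|$. So $\sigma$ misses $C_n$. If $C_n$ were not simple, its complement would be a parallel cylinder with shorter core, crossed by $\sigma$. Its area would tend to zero, which is excluded.

Hence $q_n$ splits into $C_n$ and a torus $\R^2/\Lambda_n$ slit along $v_n$. The involution reverses both $\sigma$ and the slit, so $\sigma$ joins the two ends of the slit. After changing the sign of $v_n$ if necessary, $v_n+(L,0)$ is primitive in $\Lambda_n$. Given $H>0$, choose $s_n$ with $x(u_{s_n}v_n)=H$. A subsequence of $u_{s_n}q_n$ converges to a point of $Y_A$ with parameter $H$. For a dense set of $H$ the moduli $A/H^2$ and $(1-A)/(H+L)^2$ are incommensurable, so $F$ contains all the twists.

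\step{Step 2.} \emph{$Y_A\subset F$ for some $A$.}

The set $F$ contains a periodic surface, which has a cylinder of area at least $1/2$. This cylinder persists on nearby points of $Uq$. So $q$ has cylinders $C$ with $0<y(v)\to0$ and areas tending to some $A\ge1/2$. If $A<1$ we apply Step 1. Otherwise $a=1-\operatorname{area}(C)$ tends to zero, and we construct other cylinders.

The horizontal flow on $q$ is minimal and has exactly two infinite incoming separatrices. So the first return map to the core of $C$ exchanges two arcs of a circle, and is a rotation. Accordingly, the complement of $C$ consists of two possibly degenerate parallelograms $\Pi_1,\Pi_2$. Each has a pair of horizontal sides, and their other sides are $(1-\theta)v$ and $\theta v$ respectively, with $0<\theta\le1/2$. Each horizontal side of $\Pi_1$ has length at most $2a/y(v)$ and contains the zero.

Replace $\Pi_2$ by a parallelogram $\Pi^*$ with side $\theta v$ and the same horizontal length as $\Pi_1$. Then $C$, $\Pi_1$ and $\Pi^*$ form a flat torus of area $A^*=1+O(a)$. Let $m$ be the power of two with $\frac14<m\theta\le\frac12$. The lattice of the torus has a primitive vector $\tilde v$ with $|v\times\tilde v|=mA^*$ and $|y(\tilde v)|\le y(v)$. Indeed, complete $v$ to a basis $v,z$ and take $\tilde v=mz+jv$ for a suitable odd $j$.

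The closed geodesics parallel to $\tilde v$ which miss $\Pi^*$ fill an area $1-m\theta+O(a)$, and they are also closed geodesics of $q$. Each boundary of this family touches a horizontal side of $\Pi_1$. So it cannot be widened by more than area $O(a)$ without meeting the zero. We have found cylinders of $q$ with $y(\tilde v)\to0$ and areas accumulating in $[\frac12,\frac34]$. They are not horizontal, by minimality, so Step 1 applies.

\step{Step 3.} \emph{$Y_{A'}\subset F$ for all $A'$.}

Take a surface in $Y_A$, with heights $b=A/H$ and $b'=(1-A)/(H+L)$. Give the long cylinder twist $\tau\in(0,H)$ and the simple one twist $-\tau$. There is then a vertical cylinder of circumference $b+b'$ and area $(H-\tau)(b+b')$. Let $H\to\infty$ with $\tau=(1-A')H$, and apply Step 1.

\step{Step 4.}
We can perturb a surface within $\MM_L$ so that its vertical periods are commensurable. It is then periodic. If it has two cylinders, it lies in some $Y_A$. If it has one, it is a limit of points of $Y_A$ as $A\to0$. So $\MM_L\subset F$.
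\end{proof}

\subsection{Surgeries}
A \emph{surgery} is applied to a possibly disconnected translation surface with marked points and labelled horizontal prongs. It cuts along horizontal segments of prescribed lengths issuing from the marked points, and reglues by prescribed translations. It may also insert a horizontal cylinder of prescribed circumference and height. We allow compositions of these operations. Real Rel is a surgery, and so is the inverse of a collapse: in both cases one cross-glues two slits which leave a zero in the same direction.

\begin{proof}[Proof of Theorem \ref{thm:hsc}]
The periodic case is in \cite{SW}, so assume that $q$ is not periodic.

\step{Step 1: finding $q'$.}
Let $q\in\HH(1,1)$. If a horizontal saddle connection is closed, remove the simple cylinder which it bounds. This gives a surface in $\HH(2)$ with an invariant horizontal saddle connection. If two horizontal saddle connections from the first zero to the second have equal holonomy, cross-glue them. This gives a pair of tori, or a torus with two marked points. In the remaining case we can collapse a horizontal saddle connection, and obtain a surface in $\HH(2)$.

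A nonperiodic surface in $\HH(2)$ has at most two horizontal saddle connections. Suppose there are two. If the involution exchanges them, they split the surface into a slit torus and a cylinder. If it preserves both, their complement is a torus with one boundary component, whose corners have angles $2\pi,\pi,2\pi,\pi$. This is again a slit torus.

So $q$ is obtained by a surgery $\Psi$ from a surface $q'$ in the table. The orbit closure of $q'$ is given by Ratner's theorem in the first three rows, by Proposition \ref{prop:one} in the fourth, and by Theorem \ref{thm:class} in the fifth.

\step{Step 2: the closure.}
Let $Y$ be the orbit closure of $q'$ with labelled prongs. Let $Y^\circ\subset Y$ consist of the surfaces with no more horizontal saddle connections than $q'$. It contains the orbit and has the same dimension as $Y$. On $Y^\circ$ the surgery is defined and continuous, commutes with $U$, and is injective and affine in period coordinates.

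The twist of an inserted cylinder moves at constant speed. The hypothesis of Lemma \ref{lem:circle} is clear for the space of tori, and it holds for $\overline{\MM_L}$ by the proof of Proposition \ref{prop:one}. So $\overline{Uq}$ is the closure of $\Psi(Y^\circ)$, with all twists. In particular its dimension is at least the stated one.

\step{Step 3: the upper bound.}
Suppose $\overline{Uq'}$ is $\overline{\MM_L}$ or $\HH(2)$. In a limit of points of $Uq$, the horizontal saddle connections of $q$ give relative classes with the same holonomies, and an inserted cylinder keeps its height. Each independent class imposes two affine conditions on the periods, and the height imposes one. The area is not constant on the resulting affine spaces. So the dimension is at most $7-2$ in $\HH(2)$. In $\HH(1,1)$ it is at most $9-2$ for one saddle connection, $9-4$ for two independent ones, and $9-3$ for a cylinder. These are the stated values.

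Otherwise $Y$ is a homogeneous set of tori or pairs of tori, or a closed $G$-orbit. Suppose $p_n\in Y^\circ$ and $\Psi(p_n)$ converges. The components of $p_n$ then have bounded diameter, so we may assume that $p_n$ converges in $Y$. (Here we allow the two marked points of a torus to collide.)

Generate the relative homology of $p_n$ by straight segments of bounded length. Each meets the slits a bounded number of times. After detours along the slits, they become paths of bounded length on $\Psi(p_n)$ with the same holonomies. Together with the sides of the slits and a segment crossing the inserted cylinder, they generate the relative homology of $\Psi(p_n)$. Along a subsequence their classes are constant. So the periods of $\lim\Psi(p_n)$ are the image of the periods of a point of $Y$, and the twist, under one of countably many affine maps. This gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
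Surfaces with a horizontal saddle connection are covered by Theorem \ref{thm:hsc}. Periodic surfaces give the dimensions $1,2$ in $\HH(2)$ and $1,2,3$ in $\HH(1,1)$. The others give $3,4,5$ in $\HH(2)$ and $3,4,5,6,7$ in $\HH(1,1)$.

For the remaining surfaces we use Theorem \ref{thm:class}. Case (1) gives $7$ or $9$. Case (3) gives $11/2$ by Theorem \ref{thm:fish}, and it occurs by \S\ref{sec:dim}. In case (2), by \cite{BSW}, either $\overline{Uq}$ is a closed $G$-orbit or a locus $\EE_D\subset\HH(1,1)$, or $q$ is a real Rel deformation of a lattice surface. The first two possibilities give $3$ and $5$. In the last, real Rel is a surgery, so Steps 2 and 3 above show that the dimension is $3$.
\end{proof}

\end{document}
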